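\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\val}{\mathsf v}
\newcommand{\trop}{\mathfrak{trop}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\s}{\mathbf s}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\an}{\mathrm{an}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Spec}{Spec}

\title{Family Floer SYZ duality with singular fibers for cluster varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Yuan's family Floer version of the SYZ conjecture, singular fibers included, for all acyclic cluster varieties of really full rank. The mirror is the entire Berkovich analytification of the Fock--Goncharov dual variety. On both sides the discriminant is the image of the points missed by the cluster tori. For non-acyclic seeds the same holds outside codimension two, and the dual affine cluster variety is recovered from the analytic functions on the family Floer mirror. This applies to the open positroid variety of every Grassmannian. The B-side construction works over any complete non-archimedean field and answers a question of Yuan for the natural atlas of a seed.
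\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Strominger--Yau--Zaslow conjecture \cite{SYZ} explains mirror symmetry as a duality between torus fibrations over a common base. Yuan \cite{Y2,Y3} turned it into a precise statement that includes the singular fibers. The mirror is a non-archimedean space, and its fibration must extend the dual torus fibration that family Floer theory attaches to the smooth Lagrangian fibers \cite{Y1}. This has been carried out for toric Calabi--Yau manifolds \cite{Y2}, the conifold \cite{Y3}, $A_n$ singularities \cite{Y4} and $Gr(2,4)$ \cite{YY}. Each of these examples has complex dimension $n$ and a Hamiltonian action of an $(n-1)$-torus, on which the computation relies.

In \cite[\S1.4]{Y3}, Yuan names cluster varieties as the expected source of further examples, and asks whether the dual singular fibers always sit at the points missed by the cluster tori. There are two difficulties. A cluster variety of higher rank has no such torus action, and its walls of holomorphic disks scatter, in general into infinitely many new walls. This paper deals with both.

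\subsection{Main result}
Let $N=\mathbb Z^n$ have basis $e_1,\dots,e_n$ and dual lattice $M$. A \emph{seed} $\s$ is a list $m_1,\dots,m_r\in M$, with $r\le n$, such that the integers $b_{jk}=\langle m_k,e_j\rangle$ satisfy $c_kb_{jk}=-c_jb_{kj}$ for $j,k\le r$ and some $c_k>0$. The indices $j>r$ are \emph{frozen}. We write $j\sim k$ if $j,k\le r$ and $b_{jk}\neq0$. A set $I\subset\{1,\dots,r\}$ is \emph{independent} if it contains no such pair.

The seed is \emph{acyclic} if the graph on $\{1,\dots,r\}$ with arrows $j\to k$ for $b_{jk}>0$ has no oriented cycle. It has \emph{really full rank} if the $m_k$ extend to a basis $m_1,\dots,m_n$ of $M$. In that case, exchanging $(N,e_j)$ with $(M,m_j)$ gives the \emph{dual seed} $\s^\vee$.

Consider the variety
\begin{equation}\label{eq_Z}
Z_\s=\left\{(x,x')\in(\mathbb A^r\times\mathbb G_m^{n-r})\times\mathbb A^r\ \middle|\
\begin{array}{l}x_kx_k'=x^{[m_k]_+}+x^{[-m_k]_+}\quad (k\le r),\\ \{k: x_k=0\}\text{ is independent}\end{array}\right\},
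\end{equation}
where $[\,\cdot\,]_+$ is the componentwise positive part. Let $C_k=\{x_k=x_k'=0\}$. If $\s$ is acyclic, the last condition in \eqref{eq_Z} is automatic and $Z_\s$ is the spectrum of the cluster algebra. For any seed of full rank, $\cO(Z_\s)$ is the upper cluster algebra \cite{BFZ}, and $Z_\s$ agrees with the usual models of the cluster variety outside codimension two \cite{GHK}.

Let $\s$ have really full rank. On the A-side we take $X=Z_\s(\C)$. On the B-side we take $Y=Z_{\s^\vee}$ over the Novikov field $\Lambda=\C((T^\R))$, with valuation $\val=-\log|\cdot|$ and subvarieties $C_k^\vee$. Outside codimension two, $Y$ is the Langlands dual $\mathcal X$-variety of Fock and Goncharov \cite{FG}.

A \emph{Stein K\"ahler form} is $dd^c\phi$ for an exhausting strictly plurisubharmonic function $\phi$ with complete Liouville field. It is unique up to symplectomorphism \cite{EG}. Some such condition on the form is necessary \cite{Y5}.

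\begin{thm}\label{thm_acyclic}
Let $\s$ be acyclic of really full rank, and give $X$ a Stein K\"ahler form. Then $Y$ is SYZ mirror to $X$. More precisely, Conjecture \ref{conj} holds with $B=\R^n$ and $\mathscr Y=Y^\an$, and:
\begin{enumerate}
\item $\pi$ is smooth and proper, and each fiber is a product of once-pinched $2$-tori and a torus;
\item $\Delta$ is a transverse union of submanifolds $\Delta_1,\dots,\Delta_r$, each a copy of $\R^{n-2}$;
\item $f$ is proper, and $\pi(C_k)=\Delta_k=f(C_k^\vee)$ for all $k$.
\end{enumerate}
\end{thm}

\begin{conjecture}[Yuan \cite{Y2,Y3}]\label{conj}
A Calabi--Yau manifold $X$ has a Lagrangian fibration $\pi:X\to B$ with graded fibers, and there is a tropically continuous surjection $f:\mathscr Y\to B$ from an analytic space over $\Lambda$, such that:
\begin{enumerate}
\item[(i)] the singular loci of $\pi$ and $f$ are the same set $\Delta$;
\item[(ii)] over $B_0=B\setminus\Delta$, their restrictions $\pi_0$ and $f_0$ define the same integral affine structure;
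\item[(iii)] $f_0$ is isomorphic to the family Floer dual $\pi_0^\vee:X_0^\vee\to B_0$ of $\pi_0$.
\end{enumerate}
\end{conjecture}

One calls a variety $Y$ \emph{SYZ mirror} to $X$ if moreover $\mathscr Y$ embeds in $Y^\an$ and has the same dimension. Theorem \ref{thm_acyclic} covers every acyclic exchange matrix with principal coefficients, including all finite types and the wild ones. It also covers the complements of the standard anticanonical divisors in $Gr(2,m)$, $Gr(3,6)$, $Gr(3,7)$ and $Gr(3,8)$ \cite{Sc}.

For general seeds put $V=\Spec\cO(X)$ and $V^\vee=\Spec\cO(Y)$. When these are of finite type, they contain $X$ and $Y$ as open subsets with complements of codimension at least two.

\begin{thm}\label{thm_general}
Let $\s$ be any seed of really full rank.
\begin{enumerate}
\item[(a)] The conclusions of Theorem \ref{thm_acyclic} hold for $X$ with the geometrically bounded symplectic form $\omega$ of \eqref{eq_omega}.
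\item[(b)] If $V$ is a smooth variety, then $\omega$ extends to $V$, and a diffeomorphism of $V$ isotopic to the identity carries it to a Stein K\"ahler form. The family Floer dual of $\pi_0$, with disks counted in all of $V$, is again $f_0$.
\item[(c)] If $V^\vee$ is of finite type, then restriction $\cO(V^{\vee,\an})\to\cO(X_0^\vee)$ is an isomorphism.
\end{enumerate}
\end{thm}

Parts (b) and (c) apply to all open positroid varieties and braid varieties \cite{GL,CG}. By (c), the Stein space $V^{\vee,\an}$ is determined by the smooth Lagrangian fibers alone. In the acyclic case this makes the space that fills in the singular fibers canonical, by a Hartogs theorem of the kind hoped for in \cite[\S4.1]{Y3}.

\begin{rmk}
For a non-acyclic seed the Lagrangian fibration is not constructed on the subvariety $V\setminus X$. The rank hypothesis excludes the conifold itself, so these results complement \cite{Y3} and do not contain it. From Floer theory we take the construction of \cite{Y1} as given, through the properties listed in \S\ref{ss_review}.
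\end{rmk}

\subsection{Outline of the story}
We first replace the K\"ahler form by the imaginary part of the cluster $2$-form \cite{GSV}, corrected in the frozen directions. For this form the functions $\log|x_j|$ Poisson commute. They fail to give a fibration only along the divisors $x_k=0$, where we insert a focus-focus singularity.

Such a singularity can be slid along its monodromy-invariant direction \cite{Sy}. We slide the $k$-th one far out, into a cone that is disjoint from the cones of all $j\sim k$. We then choose an almost complex structure for which each wall is a level set of a pluriharmonic function. The minimum principle confines every holomorphic disk to the walls. Walls meet only when their mutations commute, so \emph{no scattering occurs}, even for wild quivers. Finally, Jensen's formula shows that the action coordinates change across a wall by the tropical mutation of the dual seed.

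The local models are due to Auroux \cite{Au} on the A-side and to Kontsevich--Soibelman \cite[\S8]{KS} on the B-side. Their use in family Floer theory follows \cite{Y2,Y3}. Mirrors of cluster surfaces and other four-manifolds have been studied with disks \cite{BCHL} and with closed strings \cite{GV1,Gr}. Zhang \cite{Zh} constructed real analytic torus fibrations on cluster varieties whose quiver has no arrows between mutable vertices.

Homological mirror symmetry was proved by Gammage--Le \cite{GaL} for truncated cluster varieties, by Hlavinka \cite{Hl} for acyclic ones, and by Hu--Shende \cite{HS1,HS2} for a class containing the braid varieties. Gammage and Le anticipate the picture with singularities along rays. The comparison between the imaginary part of the cluster form and an affine K\"ahler form appears in \cite{HS1,HS2}. We include a proof of the version we need and claim no novelty for the idea. What is new here is the duality of the two singular fibrations in arbitrary rank.

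\subsection{Explicit mirror construction}
On $B=N_\R=\R^n$ put
\begin{equation}\label{eq_h}
h_k(t)=4+\sum_{j\sim k}\sqrt{1+t_j^2},\qquad \sigma_k(t)=t_k+h_k(t),\qquad p_k(t)=\langle m_k,t\rangle .
\end{equation}
The walls are the hypersurfaces $\{\sigma_k=0\}$, and $\Delta_k=\{\sigma_k=p_k=0\}$. The inequality
\begin{equation}\label{eq_disjoint}
\sigma_j+\sigma_k>8\qquad\text{for }j\sim k
\end{equation}
keeps non-commuting walls apart. Both fibrations are obtained from a logarithm map by replacing its $k$-th coordinate, near $x_k=0$, with $\tau_k-h_k$. On the A-side $\tau_k$ is a function of the shape $|u|^2-|v|^2$ on the surface $uv=1+y$. On the B-side it has the shape $\log^+|u|-\log^+|v|$.

The proof is organized as follows.
\begin{itemize}
\item In \S\ref{s_A} we construct $\pi$, compute its action coordinates and locate its holomorphic disks.
\item In \S\ref{s_FF} we compute the family Floer gluing maps.
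\item In \S\ref{s_B} we construct the non-archimedean fibration and find its singular locus.
\item In \S\ref{s_proof} we match the two sides.
\end{itemize}

\subsection{The missing points}
The complement of $C=\bigcup C_k$ in $Z_\s$ is the union of the cluster tori $T_I$ obtained by mutating at independent sets $I$. Following a speculation in \cite{CPU}, Yuan \cite[\S1.4]{Y3} asks for a tropically continuous map whose singular locus is exactly the image of such a set of missing points. For this atlas the answer is positive, with no rank hypothesis.

\begin{thm}\label{thm_question}
Let $\s$ be a seed with all $m_k\ne0$, and let $\Bbbk$ be a complete non-archimedean field. There is a proper tropically continuous surjection $F:Z_\s^\an\to\R^n$ whose singular locus is exactly $F(C^\an)$.
\end{thm}

For acyclic seeds, and so for all finite cluster types, $F$ is defined on the whole affine cluster variety.

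\section{Lagrangian fibration on cluster varieties: A side}\label{s_A}

\subsection{Charts and a folding lemma}
Put $y_k=x^{m_k}$. Where $x_j\neq0$ for all $j\sim k$, the function $\bar x_k=x_k'x^{-[-m_k]_+}$ is regular and $x_k\bar x_k=1+y_k$. For $I$ independent, the open set where $x_j\ne0$ for all $j\notin I$ is
\[
Z_I=\{x_k\bar x_k=1+y_k\ (k\in I)\}\subset\mathbb A^{2|I|}\times\mathbb G_m^{n-|I|}.
\]
These sets cover $Z_\s$. The torus $T_I\subset Z_I$ is given by $\bar x_k\neq0$ for $k\in I$. It has coordinates $x^I_k=1/\bar x_k$ for $k\in I$ and $x^I_j=x_j$ otherwise.

For acyclic $\s$ the independence condition in \eqref{eq_Z} follows from the equations. Otherwise some $k$ with $x_k=0$ would have incoming but no outgoing arrows within the vanishing set. Exactly one monomial in its exchange relation would vanish, which is impossible.

Let $B_I=\{t:\sigma_j(t)>1\text{ for all }j\le r,\ j\notin I\}$. By \eqref{eq_disjoint} these open sets cover $B$ as $I$ runs over the independent sets. The next lemma is used on both sides.

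\begin{lem}\label{lem_fold}
Let $Z$ be a topological space and $\nu:Z\to[-\infty,\infty)^r\times\R^{n-r}$ a continuous map such that $\{k:\nu_k=-\infty\}$ is independent at every point. Put
\[
Z^k=\{\nu_j>-\infty\text{ for all }j\sim k\},\qquad Z_I=\{\nu_j>-\infty\text{ for all }j\notin I\}.
\]
Let $\tau_k:Z^k\to\R$ be continuous, with $\tau_k=\sigma_k(\nu)$ wherever either side exceeds $1$. Define
\[
t_k=\tau_k-h_k(\nu)\ \text{ on }Z^k,\qquad t_k=\nu_k\ \text{ elsewhere},\qquad t_j=\nu_j\ \text{ for }j>r.
\]
Define $t^I:Z_I\to\R^n$ by $t^I_k=t_k$ for $k\in I$ and $t^I_j=\nu_j$ for $j\notin I$. Then $t:Z\to\R^n$ is continuous, $t^{-1}(B_I)=(t^I)^{-1}(B_I)$, and $t=t^I$ on this set.
\end{lem}

\begin{proof}
Let $S_k=\{z\in Z^k:\sigma_k(\nu(z))\le1\}$. At a point outside $Z^k$ some $\nu_j$ with $j\sim k$ is $-\infty$. There $\nu_k$ is finite, and $\sigma_k(\nu)\to+\infty$ as the point is approached. Hence $S_k$ is closed in $Z$. Off $S_k$ we have $t_k=\nu_k\in\R$, so $t$ is continuous. By \eqref{eq_disjoint}, $S_j\cap S_k=\emptyset$ for $j\sim k$.

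If $z\in S_j$, then $t_k(z)=\nu_k(z)$ for all $k\sim j$, so $\sigma_j(t(z))=\tau_j(z)\le1$. If in addition $z\in Z_I$ and $j\notin I$, then likewise $\sigma_j(t^I(z))=\sigma_j(\nu(z))\le1$. So if either $t(z)$ or $t^I(z)$ lies in $B_I$, then $z\notin S_j$ for all $j\notin I$. This gives $z\in Z_I$ and $t(z)=t^I(z)$.
\end{proof}

\subsection{Lagrangian fibration}
For the rest of this section $\s$ has really full rank, and we write $X_I=Z_I(\C)$. Put $\log x_j=\ell_j+i\theta_j$ and $\vartheta_k=\arg y_k$.

Choose a skew map $\Sigma:N_\R\to M_\R$ with $\Sigma e_k=-c_km_k$ for $k\le r$. This is possible because $c_kb_{jk}=-c_jb_{kj}$. Let $S$ be the diagonal matrix with entries $0$ for $j\le r$ and $1$ for $j>r$, and put $A=\Sigma+S$. Then
\begin{equation}\label{eq_A}
Ae_k=-c_km_k,\qquad \langle At,e_k\rangle=c_kp_k(t)\qquad(k\le r).
\end{equation}
If $At=0$, then $\langle St,t\rangle=0$. So $t$ is a combination of $e_1,\dots,e_r$, and $t=0$ by \eqref{eq_A}. Thus $A$ is invertible. Set
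\begin{equation}\label{eq_omega}
\omega=\sum_{i,j}A_{ij}\,d\ell_j\wedge d\theta_i=\operatorname{Im}\Omega+\sum_{j>r}d\ell_j\wedge d\theta_j,\qquad
\Omega=\tfrac12\sum_{i,j}\Sigma_{ij}\,d\log x_j\wedge d\log x_i .
\end{equation}
We also write $\vol=d\log x_1\wedge\dots\wedge d\log x_n$.

The local model is the surface $\cS=\{uv=1+y\}\subset\C^2\times\C^*$. Put $p=\log|y|$, $\vartheta=\arg y$, and
\[
\omega_\cS=\operatorname{Im}\frac{dv\wedge du}{y}=dp\wedge d\arg u-d\log|u|\wedge d\vartheta .
\]
The circle action $(e^{i\alpha}u,e^{-i\alpha}v)$ has moment map $p$ and a single fixed point $o$. Let $R$ generate the flow $(e^su,e^{-s}v)$.

For $|1+y|<\frac12$, multiply $v$ by a holomorphic unit to get $\tilde v$ with $u\tilde v=-\log(-y)$. Choose the following smooth functions:
\begin{itemize}
\item $g:[0,\infty)\to[0,\infty)$ with $g'>0$, equal to $a/2$ near $a=0$ and to $\frac12\log a$ for $a\ge4$;
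\item a nonincreasing $\chi_0$, equal to $1$ on $[0,2]$ and to $0$ on $[4,\infty)$;
\item a cutoff $\chi_1(|1+y|)\in[0,1]$, equal to $1$ near $y=-1$ and supported in $|1+y|<\frac12$.
\end{itemize}
Define
\[
\tau=\chi_1\cdot\Big(\chi_0(|\tilde v|^2)g(|u|^2)-\chi_0(|u|^2)g(|\tilde v|^2)\Big)+(1-\chi_1)\log|u|,\qquad z=e^{-\tau+i\vartheta}.
\]
Since $|u\tilde v|<1$ on the support of $\chi_1$, direct differentiation gives the following.
\begin{enumerate}
\item[(T1)] $R\tau>0$ off $o$, and $R\tau=1$ for $\tau\ll0$. The map $(\tau,y)$ induces a homeomorphism $\cS/S^1\cong\R\times\C^*$, which is a diffeomorphism off $o$.
\item[(T2)] $\tau=\log|u|$ if $|u|\ge2$ or $|p|\ge1$.
\item[(T3)] On $\{y=-1\}$ we have $u=0$ iff $\tau\le0$, and $v=0$ iff $\tau\ge0$.
\item[(T4)] Near $o$, put $z_1=(u-\overline{\tilde v})/\sqrt2$ and $z_2=(\bar u+\tilde v)/\sqrt2$. Then $\omega_\cS$ is the standard K\"ahler form in $(z_1,z_2)$, $p=\frac12(|z_1|^2-|z_2|^2)$, and $z=-e^{-z_1z_2}$.
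\end{enumerate}
So $(\tau,p):\cS\to\R^2$ is a proper Lagrangian fibration with one focus-focus point $o$.

Where $x_j\ne0$ for all $j\sim k$, let
\[
\pr_k=\big(x_ke^{h_k(\ell)},\ \bar x_ke^{-h_k(\ell)},\ y_k\big)\in\cS,\qquad \tau_k=\tau\circ\pr_k,\qquad \mathsf z_k=z\circ\pr_k .
\]
By (T1) and (T2), Lemma \ref{lem_fold} applies with $\nu=\ell$. We call the resulting map $\pi:X\to B$ and write $L_b=\pi^{-1}(b)$.

\begin{lem}\label{lem_product}
The maps $\pr_k$, $k\in I$, are components of a diffeomorphism $X_I\cong\cS^I\times T^*\mathbb T^{n-2|I|}$. Let $(\mu,\theta'')$ be the canonical coordinates on the last factor. Then $((p_k)_{k\in I},\mu)$ is a linear coordinate system on the space of $(\ell_j)_{j\notin I}$, and
\begin{equation}\label{eq_product}
\omega=\omega_I+\sum_{k\in I}dH_k\wedge d\vartheta_k,\qquad \omega_I=\sum_{k\in I}c_k\,\pr_k^*\omega_\cS+d\mu\wedge d\theta'' ,
\end{equation}
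where each $H_k$ is a function of $(p,\mu)$ with bounded differential.
\end{lem}

\begin{proof}
The $m_k$ with $k\in I$ are part of a basis of the lattice of monomials in $(x_j)_{j\notin I}$. Let $\theta''$ be the arguments of the remaining basis monomials. By \eqref{eq_A}, the terms of \eqref{eq_omega} involving $x_k$ are
\[
c_k(dp_k\wedge d\theta_k-d\ell_k\wedge d\vartheta_k)=c_k\,\pr_k^*\omega_\cS+c_k\,dh_k\wedge d\vartheta_k .
\]
The other terms can be written as $d\mu\wedge d\theta''+\sum_k dl_k\wedge d\vartheta_k$, with $\mu$ and $l_k$ linear in $(\ell_j)_{j\notin I}$. Put $H_k=c_kh_k+l_k$. A linear relation among the $p_k$ and $\mu$ would give a null vector of $\omega$ on $T_\emptyset$, which contradicts the invertibility of $A$.
\end{proof}

Let $\xi_k$ be defined by $\iota_{\xi_k}\omega_I=-dH_k$. It is a combination, with bounded coefficients, of the generators of the torus action with moment map $(p,\mu)$. So the bundle map
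\begin{equation}\label{eq_Gamma}
\Gamma=1+\sum_{k\in I}\xi_k\otimes d\vartheta_k
\end{equation}
has inverse $1-\sum\xi_k\otimes d\vartheta_k$, preserves each $d\mathsf z_k$, and satisfies $\Gamma^*\omega_I=\omega$.

\begin{prop}\label{prop_fib}
The form $\omega$ is an exact symplectic form on $X$. The map $\pi$ is a smooth proper Lagrangian fibration with critical set $C$ and $\pi(C_k)=\Delta_k$. It satisfies (1) and (2) of Theorem \ref{thm_acyclic}. The smooth fibers have Maslov class zero, and $\vol$ has constant phase on them. Complex conjugation is anti-symplectic and preserves every fiber.
\end{prop}

\begin{proof}
The form is smooth by \eqref{eq_product} and nondegenerate by \eqref{eq_Gamma}. The divisors $\{x_k=0\}$ are irreducible and principal, so $H^2(X;\R)\to H^2(T_\emptyset;\R)$ is injective. Since $\omega$ is exact on $T_\emptyset$, it is exact.

By Lemma \ref{lem_fold}, over $B_I$ the map $\pi$ is the product fibration $((\tau_k,p_k)_{k\in I},\mu)$ followed by a diffeomorphism of the base. The $H_k$ are constant on its fibers, so the fibers are Lagrangian by \eqref{eq_product}. This gives all the claims on properness, critical points and fibers. The claim on conjugation is clear from the formulas.

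On $X_I$, the form $\vol$ is up to sign the product of the forms $du\wedge dv/y$ and the invariant form of the remaining torus. So it has no zeros, and it restricts to $i^n$ times a real volume form on each smooth fiber. Hence these fibers are totally real of Maslov class zero for the complex structure $J_0$ of $X$.

Finally, $\omega(\xi,J_0\xi)\ge0$ for all $\xi$ by \eqref{eq_omega}. Take any K\"ahler form $\omega_K$. On a compact set and for small $\epsilon>0$, the form $\omega+\epsilon\omega_K$ tames both $J_0$ and a given $\omega$-tame structure, and $TL_b$ is close to a Lagrangian subbundle for it. So the Maslov indices for $\omega$ and for $J_0$ agree.
\end{proof}

\subsection{Action coordinates}\label{ss_action}
Let $\bar\tau(s,p)$ be the mean of $\log|u|$, with respect to $d\vartheta$, over the circle $\{\tau=s,\ \log|y|=p\}$ in $\cS/S^1$. It is continuous, because $\log|1+y|-\mathrm{const}\le\log|u|\le\mathrm{const}$ on compact sets. For fixed $p$ it is an increasing bijection of $\R$, equal to $s$ for $s\ge1$. Put $\kappa=\bar\tau(0,0)<1$.

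Define $\mathsf a:B\to N_\R$ by
\[
\mathsf a_k=\bar\tau(\sigma_k,p_k)-h_k\quad(k\le r),\qquad \mathsf a_j=t_j\quad(j>r).
\]
The map that changes only the $k$-th coordinate in this way is a homeomorphism supported in $\{\sigma_k\le1\}$. For $j\sim k$ these supports are disjoint. For $j\not\sim k$ neither formula involves the other coordinate. So $\mathsf a$ is a composite of commuting homeomorphisms. It preserves each $B_I$, and on $B_I$
\begin{equation}\label{eq_a}
p_k\circ\mathsf a=p_k,\qquad\sigma_k\circ\mathsf a=\bar\tau(\sigma_k,p_k)\qquad(k\in I).
\end{equation}

The \emph{chamber} $\mathcal C_I$ is the set where $\sigma_k<0$ for $k\in I$ and $\sigma_j>0$ for $j\notin I$. Call an open set $U$ \emph{$I$-admissible} if there is an independent $I'\supset I$ such that
\begin{itemize}
\item $U\subset B_{I'}$;
\item $U$ misses $\{p_k=0,\ \sigma_k\ge0\}$ for $k\in I$;
\item $U$ misses $\{p_k=0,\ \sigma_k\le0\}$ for $k\in I'\setminus I$.
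\end{itemize}
Every $b\in\overline{\mathcal C_I}\cap B_0$ has an $I$-admissible neighborhood, with $I'=\{k:\sigma_k(b)\le1\}$.

\begin{lem}\label{lem_action}
Over an $I$-admissible set the fibers lie in $T_I$, and $\theta^I=\arg x^I$ identifies each of them with $N_\R/2\pi N$. For the induced identification $H_1(L_b)=N$, action coordinates are given by
\begin{equation}\label{eq_q}
q^I=A\mathsf a+\sum_{k\in I}\max\{0,\langle A\mathsf a,e_k\rangle\}\,m_k\ \in M_\R .
\end{equation}
\end{lem}

\begin{proof}
The first assertion follows from (T1) and (T3). Since $d\log y_k\wedge d\log(1+y_k)=0$, formula \eqref{eq_omega} also holds in the coordinates $x^I$. So $\langle A\ell^I,d\theta^I\rangle$ is a primitive of $\omega$ on $T_I$, where $\ell^I=\ell-\sum_{k\in I}\log|1+y_k|\,e_k$.

Averaging its periods over parallel loops shows that the action is $A$ applied to the mean of $\ell^I$ on $L_b$. The mean of $\ell$ is $\mathsf a(b)$. By Jensen's formula, the mean of $\log|1+y_k|$ is $\max\{0,p_k(b)\}$. Now use \eqref{eq_A} and \eqref{eq_a}.
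\end{proof}

\subsection{Holomorphic disks}\label{ss_disks}
Off $o$, the plane field $\ker dz$ on $\cS$ is symplectic because $R\tau>0$, and $z$ orients its symplectic complement positively. So a compatible almost complex structure making $z$ holomorphic amounts to a compatible structure on this plane field. Choose one, $J_\cS$, with these properties:
\begin{itemize}
\item it is standard in $(z_1,z_2)$ near $o$;
\item it has the flat metric $|d\log u|^2+|d\log y|^2$ where $\tau\ge1$ or $|p|\ge2$;
\item it is $R$-invariant for $\tau\ll0$.
\end{itemize}
Its metric is complete and has bounded geometry. The forms $d\tau$, $d\log y$ and the generator of the circle action are bounded.

On $X_I$ put $J_I=\Gamma^{-1}(J_\cS^{\oplus I}\oplus J_{\mathrm{flat}})\Gamma$. This structure is $\omega$-compatible and makes $\mathsf z_k$ holomorphic for $k\in I$. Take a cutoff $\chi$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$, and set
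\[
K=\sum_I\Big(\prod_{k\in I}\chi(\sigma_k\circ\pi)\prod_{j\le r,\ j\notin I}\big(1-\chi(\sigma_j\circ\pi)\big)\Big)J_I,\qquad J=K(-K^2)^{-1/2}.
\]
By \eqref{eq_disjoint} only independent sets contribute, and $J$ is $\omega$-compatible.

\begin{lem}\label{lem_J}
The function $\mathsf z_k$ is $J$-holomorphic on $\{\sigma_k\circ\pi<2\}$, and there $\sigma_k\circ\pi=-\log|\mathsf z_k|$. For every compact $P\subset B$ and $E>0$, there is a compact subset of $X$ that contains all $J$-holomorphic disks of area at most $E$ with boundary over $P$. This remains true if $X$ is enlarged, or $J$ is changed, outside a slightly larger compact set.
\end{lem}

\begin{proof}
On $\{\sigma_k\circ\pi<2\}$ only sets $I\ni k$ contribute. All these $J_I$ act in the same way on the span of the Hamiltonian fields of $\tau_k$ and $\vartheta_k$, and they preserve it. So $K^2=-1$ and $J=K$ on this span, which gives the first claim.

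The maps $\Gamma^{\pm1}$ are bounded. Hence the metric of $J_I$ is uniformly equivalent to $\sum_{k\in I}\pr_k^*g_\cS+\sum_{j\notin I}|d\log x_j|^2$. Where $\tau_k\ge1$ the $k$-th summand is flat, and it may be replaced by $|d\log x_k|^2$ because $dh_k$ is bounded. So over $B_I\cap\{\sigma_k<4\text{ for }k\in I\}$, the metric of $J$ is uniformly equivalent to that of $J_I$.

It follows that $\pi$ is Lipschitz and the metric is complete. Moreover, balls of a fixed radius are uniformly bi-Lipschitz to Euclidean balls. The monotonicity lemma \cite{Si} then bounds from below the area of a curve crossing any such ball. This gives the remaining claims.
\end{proof}

\begin{prop}\label{prop_disks}
A fiber over a chamber bounds no nonconstant $J$-holomorphic stable disk. Suppose $b\in B_0$ lies on the wall $\{\sigma_k=0\}$ and on no other. Then the class of every nonconstant stable disk on $L_b$ is a positive multiple of one class $\beta_k$, with
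\[
\partial\beta_k=\operatorname{sign}(p_k(b))\,e_k,\qquad \frac1{2\pi}\int_{\beta_k}\omega=c_k|p_k(b)|.
\]
\end{prop}

\begin{proof}
There are no sphere components, since $\omega$ is exact. Let $\varphi$ be a disk with boundary on $L_b$, and put $s_j=\sigma_j\circ\pi\circ\varphi$. By Lemma \ref{lem_J}, $s_j$ is harmonic where $s_j<2$.

If $\sigma_j(b)>0$, the strong minimum principle gives $s_j>0$ everywhere. By (T3), $x_j\circ\varphi$ then has no zeros.

Suppose $\sigma_k(b)\le0$. By \eqref{eq_disjoint} the previous case applies to every $j\sim k$. So $y_k\circ\varphi$ has no zeros, and $\vartheta_k$ lifts to a real function on the disk. Let $G$ be a smooth function with $G'>0$ on $(-\infty,2)$ and $G'=0$ elsewhere. Stokes' formula gives
\[
-\int G'(s_k)|ds_k|^2=\int G'(s_k)\,ds_k\wedge d\vartheta_k=G(\sigma_k(b))\int_{\partial}d\vartheta_k=0 .
\]
So $s_k$ is constant. If $\sigma_k(b)<0$, then $\bar x_k\circ\varphi$ has no zeros by (T3).

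For $b\in\mathcal C_I$, the disk therefore lies in $T_I$. This torus retracts onto $L_b$, so the disk has zero area.

For $b$ on the wall between $\mathcal C_I$ and $\mathcal C_{I\cup k}$, the disk lies in the subset of $X_{I\cup k}$ where $\bar x_l\ne0$ for $l\in I$. This subset is $\cS\times(\C^*)^{n-2}$. Its second homology relative to $L_b$ is generated by the disk swept out by the circle $e_k$ along a path to $C_k$. The area is read off from the moment map $c_kp_k$.
\end{proof}

\subsection{Comparison with the Stein form}

\begin{prop}\label{prop_Stein}
Suppose $V$ is a smooth variety. Then $\omega$ extends to an exact symplectic form on $V$. A diffeomorphism $\psi$ of $V$, isotopic to the identity, carries it to a Stein K\"ahler form. The tori $\psi(L_b)$ are graded with respect to $\vol$.
\end{prop}

\begin{proof}
The complement $V\setminus X$ has codimension at least two. So $\Omega$, $\vol$ and the frozen variables extend, the last two without zeros, and $H^2(V)=H^2(X)$. Since $\omega^n$ is a nonzero constant multiple of $\vol\wedge\overline{\vol}$, the first claim follows.

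\smallskip\noindent\emph{Step 1: an embedding with quadratic Poisson brackets.}
Choose a projective compactification $\bar V$ with simple normal crossing boundary $D=\sum D_i$ and an ample divisor $H=\sum a_iD_i$ with all $a_i>0$. We may assume that the $2n$ toric divisors $x_j=0,\infty$ of $T_\emptyset\subset(\mathbb P^1)^n$ occur among the $D_i$. Indeed, $\vol$ has poles along them, so they are not centered in $V$.

The divisor $E=\operatorname{div}(\vol)+D$ is effective and supported on $D$. For small rational $\epsilon>0$, the divisor $E+\epsilon H\sim_{\mathbb Q}K_{\bar V}+D+\epsilon H$ is the adjoint divisor of a klt pair. Its section ring is therefore finitely generated \cite[Corollary 1.1.2]{BCHM}. Choose $e\in\mathbb N$ so that the spaces $F_d=H^0(de(E+\epsilon H))$ form a ring generated in degree one. Their union is $\cO(V)$.

If $\epsilon$ is small, membership in $F_d$ is decided by the pole orders along the components $D_i\not\subset\operatorname{Supp}E$. To see this, note that the $2n$ toric components bound the Laurent exponents by $\mathrm{const}\cdot de\epsilon$. So the pole orders along all other components are at most $de$.

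Along a component $D_i\not\subset\operatorname{Supp}E$, the forms $d\log x_j$ are a basis of the logarithmic forms. So the fields $\partial_j=x_j\partial/\partial x_j$ do not increase the pole order there.

Let $f,g\in F_1$, and consider the Poisson bracket of $\omega$. The function $\{f,g\}$ is regular on $V$ and is a constant combination of products $\partial_if\,\partial_jg$. Hence it lies in $F_2=F_1\cdot F_1$.

Since $A^{-1}+A^{-T}=2A^{-1}SA^{-T}$, the bracket $\{\bar f,g\}$ is a constant combination of products $\overline{\partial_vf}\,\partial_vg$, where $v=A^{-1}e_j^*$ and $j>r$. By \eqref{eq_A} these $\partial_v$ annihilate all $y_k$. So they preserve $\cO(V)$, and hence $F_1$.

Let $\mathbf f=(1,f_1,\dots,f_m)$ be a basis of $F_1$, and put $\rho=\log|\mathbf f|^2$. All brackets among the $f_a$ and $\bar f_a$ are $O(|\mathbf f|^2)$. So the Hamiltonian field $\xi$ of $\rho$ satisfies $|\xi\mathbf f|=O(|\mathbf f|)$. Consequently $d^c\rho(\xi)$ and the norm of $\xi$ for the Fubini--Study form $dd^c\rho$ are bounded. Here $d^c=-d\circ J_0$.

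\smallskip\noindent\emph{Step 2: two estimates.}
Let $h$ be increasing and strictly convex, and $s\in[0,1]$. Put $P=dd^ch(\rho)$ and $\omega'=s\omega+P$. This form tames $J_0$. Define $\eta$ by $\iota_\eta\omega'=-d\rho$, and put $Q=\omega'(\eta,J_0\eta)=d^c\rho(\eta)$. Then $Q\ge h'|\eta|_{FS}^2+h''Q^2$, so
\begin{equation}\label{eq_Q1}
0\le Q\le1/h'',\qquad |\eta|_{FS}^2\le1/(h'h'').
\end{equation}
Now let $s=1$, and write $|\cdot|_0^2=\omega(\cdot,J_0\cdot)\ge0$. Evaluating $\iota_{\eta-\xi}\omega=-\iota_\eta P$ on $J_0(\eta-\xi)$ gives $|\eta-\xi|_0^2+|\eta|_P^2\le|\eta|_P|\xi|_P\le|\xi|_P^2$. Since $|\xi|_0^2=d^c\rho(\xi)$, Step 1 yields
\begin{equation}\label{eq_Q2}
Q\le2|\xi|_0^2+2|\xi|_P^2\le\mathrm{const}\cdot(1+h'+h'').
\end{equation}

\smallskip\noindent\emph{Step 3: Moser's argument.}
If a path of such forms has derivative $d\alpha$, then $\dot\rho=-\alpha(\eta)$ along the Moser flow. We use three paths, each with $t\in[0,1]$, and check that $\rho$ stays bounded along trajectories in both time directions.

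The first path is $\omega+t\,dd^ch_1(\rho)$ with $h_1=(1+\rho)^{3/2}$. By \eqref{eq_Q2}, $|\dot\rho|=h_1'Q\le\mathrm{const}\cdot(1+\rho)$.

The second path is $\omega+dd^c\tilde h_t(\rho)$ with $\tilde h_t=h_1+th_2$, for any increasing convex $h_2$. Here $\dot\rho=-h_2'Q\le0$, which bounds $\rho$ in forward time. By \eqref{eq_Q1},
\[
\frac{d}{dt}\,\tilde h_t'(\rho)=h_2'\,(1-\tilde h_t''Q)\ge0 .
\]
This bounds $h_1'(\rho)$, and hence $\rho$, in backward time.

The third path is $(1-t)\omega+dd^ch(\rho)$ with $h=h_1+h_2$. Let $\lambda$ be a primitive of $\omega$, and choose $h_2$ so that $h'h''\ge|\lambda|_{FS}^2$ everywhere. Then $|\dot\rho|\le1$ by \eqref{eq_Q1}.

Along the Liouville flow of $d^ch(\rho)$ we have $0\le\dot\rho=h'Q\le h'/h''$, so this flow is complete too. Thus $dd^ch(\rho)$ is a Stein K\"ahler form.

Throughout the isotopy the image of $L_b$ is totally real for $J_0$. This holds at the start by Proposition \ref{prop_fib}, and afterwards because the forms tame $J_0$. So the phase of $\vol$ on it stays null-homotopic.
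\end{proof}

\section{Family Floer T-duality construction}\label{s_FF}

\subsection{Family Floer mirror construction: a quick review}\label{ss_review}
Let $\pi_0$ be a smooth Lagrangian torus fibration on an open subset of a symplectic manifold that is closed or convex at infinity. Assume that the fibers are semipositive and unobstructed. Yuan \cite[Theorem 1.1]{Y1} constructs an affinoid torus fibration $\pi_0^\vee:X_0^\vee\to B_0$ and a superpotential $W$, unique up to isomorphism.

The hypotheses on the fibers hold if they have Maslov class zero and are preserved by an anti-symplectic involution \cite{So,Y1}. So they hold here by Proposition \ref{prop_fib}. Convexity serves only to ensure Gromov compactness, so by Lemma \ref{lem_J} the construction also applies to $(X,\omega,J)$. We give the fibers their translation-invariant spin structures and put $E(\beta)=\frac1{2\pi}\int_\beta\omega$.

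We use three properties of the construction; see \cite[\S1.3]{Y1}.

\begin{enumerate}
\item[(F1)] \emph{Charts.} Each point of $B_0$ has a neighborhood $U$ such that any fiber $L$ over $U$ provides an isomorphism $(\pi_0^\vee)^{-1}(U)\cong\trop^{-1}(q(U))$, where $q$ denotes action coordinates. The monomials $w^\gamma$, $\gamma\in H_1(L)$, satisfy $\val(w^\gamma)=\langle q,\gamma\rangle$. The size of $U$ comes from the reverse isoperimetric inequality and depends only on $J$ near these fibers. We take $U$ so small that the energy of a holomorphic disk class varies over $U$ by at most a factor of two.

\item[(F2)] \emph{Transitions.} A short path of fibers, or a path of almost complex structures, changes the chart by
\[
w'^\gamma=w^\gamma\exp\sum_\beta\langle\mathfrak c_\beta,\gamma\rangle\,w^\beta,\qquad\mathfrak c_\beta\in H^1(L;\R).
\]
Here $w^\beta$ is $w^{\partial\beta}$ times the power of $T$ that makes its valuation $E(\beta)$. The sum runs over Maslov-zero classes that are sums of classes of stable disks occurring along the path. These maps satisfy the cocycle condition and preserve $W$.

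\item[(F3)] \emph{Locality and invariance.} Suppose the two ends of the path bound no Maslov-zero disks of energy at most $E(\beta)$. Then $\mathfrak c_\beta$ is determined by the parametrized moduli spaces of Maslov-zero disks up to that energy. So it depends only on a neighborhood of these disks and of the fibers, and not on the choice among taming forms that give the disks the same energies. It is unchanged by deformations of $J$ during which these moduli spaces stay compact and the ends acquire no such disks.
\end{enumerate}

Property (F3) expresses the independence of choices proved in \cite{Y1}. It is used in \cite{Y2,Y3} to compare a manifold with its partial compactifications. It also allows $\omega$ and $J$ to be deformed together, keeping the Lagrangians and the energies fixed: on a compact set, subdivide the deformation into steps on which one form tames all the structures.

\subsection{Wall-crossing}
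By Proposition \ref{prop_disks} and (F2), paths inside a chamber give trivial transitions. So Lemma \ref{lem_action} and (F1) provide coordinates $w_I^\gamma$, $\gamma\in N$, on $X_0^\vee$ over $\mathcal C_I$, with $\val(w_I)=q^I$. They extend as a chart over a neighborhood of each point of $\overline{\mathcal C_I}\cap B_0$.

\begin{prop}\label{prop_wall}
Across the wall between $\mathcal C_I$ and $\mathcal C_{I\cup k}$,
\begin{equation}\label{eq_mutation}
w_{I\cup k}^\gamma=w_I^\gamma\,\big(1+w_I^{-e_k}\big)^{-\langle m_k,\gamma\rangle}.
\end{equation}
\end{prop}

\begin{proof}
Cross the wall from $\sigma_k>0$ to $\sigma_k<0$ at a point of $B_0$ that lies on no other wall. Identify the groups $H_1$ along the path, and put $\mathsf y=w^{\beta_k}$. By Proposition \ref{prop_disks} and (F2), the transition is $w'^\gamma=w^\gamma G_\gamma(\mathsf y)$, where $G_\gamma\in1+\mathsf y\R[[\mathsf y]]$ is multiplicative in $\gamma$. We claim that
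\begin{equation}\label{eq_G}
G_\gamma=(1+\mathsf y)^{-\langle m_k,\gamma\rangle},
\end{equation}
where $\langle m_k,\gamma\rangle$ is the winding number of $y_k$ along $\gamma$.

The claim implies \eqref{eq_mutation}. If $p_k<0$, then $\mathsf y=w_I^{-e_k}$, and $\theta^I$ and $\theta^{I\cup k}$ give the same basis of $H_1$. If $p_k>0$, then $\mathsf y=w_I^{e_k}$, and $1+y_k$ winds like $y_k$. So the class $\gamma$ for $\theta^{I\cup k}$ is the class $\gamma+\langle m_k,\gamma\rangle e_k$ for $\theta^I$. Both cases give \eqref{eq_mutation}.

\smallskip\noindent\emph{Step 1: reduction to one point.}
By the cocycle condition, $G$ is locally constant along the wall away from the other walls. At a point of $B_0$ where exactly two walls $k$ and $l$ meet, the cocycle condition is an identity of power series in the independent variables $w^{\beta_k}$ and $w^{\beta_l}$. Setting the second to zero shows that $G$ does not change across the wall $l$.

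Each half-wall $\{\sigma_k=0,\ \pm p_k>0\}$ is connected, and the points not yet considered have codimension two in it. So it suffices to prove \eqref{eq_G} near the point $b_0\in\Delta_k$ with $t_j=0$ for all $j\ne k$. There $\sigma_j\ge4$ for $j\neq k$, so $J=J_{\{k\}}$ near $L_{b_0}$.

\smallskip\noindent\emph{Step 2: deformation to the standard model.}
Work in a neighborhood $N_1\times N_2\subset\cS\times T^*\mathbb T^{n-2}$ of $L_{b_0}$, with $N_1=\{|\tau|<\varepsilon,\ |p|<\varepsilon\}$. Scaling $H_k$ to zero in \eqref{eq_product} and \eqref{eq_Gamma} deforms $(\omega,J)$ to a product.

By (T4), there is an equivariant identification of a neighborhood of $o$ with a neighborhood of $0\in\C^2$, holomorphic for $J_\cS$, under which $1+z=Z_1Z_2$. Choose an $S^1$-invariant K\"ahler form $\omega_1$ on $\C^2$ that is standard outside a compact set and agrees with $\omega_\cS$ near $0$. Let $\mu_1$ be its moment map, with $\mu_1(0)=0$.

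The maps $(p,z)$ and $(\mu_1,Z_1Z_2-1)$ are quotient maps of circle actions that are free away from the fixed point. The base $N_1/S^1$ is homotopy equivalent to a circle. So the identification extends to an equivariant embedding $\Phi:N_1\to\C^2$ intertwining the two maps.

The forms $\omega_\cS$ and $\Phi^*\omega_1$ agree near $o$, have the same moment map, and have reduced forms of the same sign. Hence the linear path between them is symplectic and keeps the fibers Lagrangian. Along it choose compatible structures making $z$ holomorphic, starting at $J_\cS$ and ending at the complex structure of $\C^2$.

Throughout both deformations, $z$ is holomorphic and its level sets carry a product structure. On a disk, $z$ has no zeros and has constant modulus on the boundary, so it is constant. The only nonconstant disks are therefore the branched covers of the disk in $\{z=-1\}$ bounded by a circle orbit, times a point of $N_2$. Their energies do not change. By (F3), $G$ does not change either.

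Embed $N_2$ holomorphically and equivariantly in $(\C^*)^{n-2}\subset\C^{n-2}$, and extend its form to a toric K\"ahler form. In $\C^n$ the Maslov index is twice the intersection number with $\{(Z_1Z_2-1)Z_3\cdots Z_n=0\}$. So the Maslov-zero disks are the ones just listed. By (F3), $G$ is also the transition map in $\C^n$.

\smallskip\noindent\emph{Step 3: computation.}
The Maslov-two disks in $\C^n$ are known \cite[\S5]{Au}, \cite{Y2}. The superpotential is
\[
w^{\alpha_0}+\sum_{j\ge3}w^{\alpha_j}\quad\text{for }|z|<1,\qquad\qquad w'^{\alpha_0}(1+\mathsf y')+\sum_{j\ge3}w'^{\alpha_j}\quad\text{for }|z|>1 .
\]
Here $\mathsf y'=\mathsf yG_{\partial\beta_k}$, the class $\gamma_0=\partial\alpha_0$ has $\langle m_k,\gamma_0\rangle=1$, and the $\partial\alpha_j$ with $j\ge3$ are a basis of $H_1(N_2)$. The transition preserves $W$ and the grading by $H_1/\mathbb Ze_k$. Therefore $G_\gamma=1$ for $\gamma\in H_1(N_2)$, and
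\[
G_{\gamma_0}\,(1+\mathsf y')=1 .
\]
Step 2 applies equally with $1/z$ in place of $z$, which exchanges the two sides of the wall. This gives a class $\gamma_1$ with $\langle m_k,\gamma_1\rangle=-1$ and $G_{\gamma_1}=1+\mathsf y$.

Now $\gamma_0+\gamma_1\equiv a\,\partial\beta_k$ modulo $H_1(N_2)$ for some integer $a$. So $G_*=G_{\partial\beta_k}$ satisfies
\[
G_*^{\,a}\,(1+\mathsf yG_*)=1+\mathsf y .
\]
Comparing lowest-order terms forces $G_*=1$, whether or not $a=0$. Hence $G_{\gamma_0}=(1+\mathsf y)^{-1}$, which proves \eqref{eq_G}.
\end{proof}

\subsection{Change of the ambient space}
The next lemma is an open-string analogue of the locality for complete embeddings in \cite{GV2}.

\begin{lem}\label{lem_ambient}
Suppose $V$ is a smooth variety. The mirror of $(V,\pi_0)$, computed with an almost complex structure that is convex at infinity, is isomorphic over $B_0$ to the mirror of $(X,J,\pi_0)$.
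\end{lem}

\begin{proof}
By Proposition \ref{prop_Stein}, $(V,\omega)$ is convex at infinity. Exhaust $X$ by compact sets $K_i$. Choose tame structures $J_i$ on $V$ that are convex at infinity and equal to $J$ on $K_i$. Join $J_i$ to $J_{i+1}$ by a path of such structures that is constant on $K_i$.

Fix a locally finite cover of $B_0$ by charts as in (F1) for $J$, centered at points off the walls. Each of these charts also serves for $J_i$ once $i$ is large. Fix finitely many charts and a bound $E$. By Lemma \ref{lem_J}, for large $i$ all relevant disks of energy at most $E$ are $J$-holomorphic disks in $X$. In particular, the central fibers bound no such disks.

By (F2), the isomorphism from the $J_i$-mirror to the $J_{i+1}$-mirror therefore tends to the identity in each chart. By (F3), the transition maps for $J_i$ tend to those for $J$. Both limits are in the non-archimedean supremum norm. So the infinite composition of these isomorphisms converges in each chart, and the limits glue to the required isomorphism.
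\end{proof}

\section{Tropically continuous fibration on cluster varieties: B side}\label{s_B}

Recall from \cite{KS,Y3} that a map to $\R^n$ is \emph{tropically continuous} if locally it is a continuous function of the valuations of finitely many nonzero rational functions. A point of the base is \emph{smooth} if the map is isomorphic near it to the tropicalization map of a torus. The smooth points form an open set with an integral affine structure.

In this section $\s$ is any seed with all $m_k\neq0$, and $Z=Z_\s^\an$ over a complete non-archimedean field. Fix a number $\kappa<1$. Let $\nu$ be obtained from $(\log|x_j|)_j$ by an invertible linear map of the following shape:
\begin{itemize}
\item for $k\le r$, $\nu_k$ is $d_k\log|x_k|$, with $d_k>0$, plus a linear form in the frozen $\log|x_j|$;
\item for $j>r$, $\nu_j$ is a linear form in the frozen $\log|x_j|$.
\end{itemize}
Then $\log|y_k|=\hat p_k(\nu)$ for a linear form $\hat p_k$ in the frozen coordinates and the coordinates $j\sim k$.

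On $Z^k$ write $a_k=\sigma_k(\nu)-\kappa=d_k\log|x_k|+g_k$, where $g_k$ is real-valued and continuous. Put
\begin{align*}
a_k'&=d_k\log|\bar x_k|-d_k\log\max\{1,|y_k|\}-g_k,\\
\delta_k&=\log\max\{1,|y_k|\}-\log|1+y_k|\ \in[0,\infty],\\
\tau_k&=\kappa+\max\{a_k,0\}-\max\{a_k',0\}.
\end{align*}
We have $a_k+a_k'=-d_k\delta_k\le0$, and $\delta_k=0$ unless $|y_k|=1$. Consequently
\begin{equation}\label{eq_cases}
\tau_k-\kappa=\begin{cases}\ \ a_k&\text{if }a_k>0\text{ or }|y_k|\ne1,\\-a_k'&\text{if }a_k'>0\text{ or }|y_k|\ne1.\end{cases}
\end{equation}
Also, $a_k>0$ iff $\tau_k>\kappa$, and $a_k'>0$ iff $\tau_k<\kappa$. So Lemma \ref{lem_fold} applies. Let $F:Z\to\R^n$ be the resulting map.

Put $\hat\Delta_k=\{\sigma_k=\kappa,\ \hat p_k=0\}$. In this section, $I$-admissible sets are defined as in \S\ref{ss_action}, with $\sigma_k-\kappa$ and $\hat p_k$ replacing $\sigma_k$ and $p_k$ in the last two conditions.

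On $T_I^\an$, the map $\nu^I=\nu+\sum_{k\in I}d_k\delta_ke_k$ is finite, because
\[
\log|x_k|+\delta_k=\log|x_k^I|+\log\max\{1,|y_k|\}.
\]
This formula also shows that $\nu^I$ is the tropicalization map of $T_I$ followed by a piecewise linear homeomorphism.

\begin{thm}\label{thm_B}
The map $F$ is proper, surjective and tropically continuous. For an $I$-admissible set $U$,
\begin{equation}\label{eq_local}
F^{-1}(U)=(\nu^I)^{-1}(U)\subset T_I^\an,\qquad\text{and }F=\nu^I\text{ there}.
\end{equation}
The singular locus of $F$ is $\bigcup\hat\Delta_k$, and $F(C_k^\an)=\hat\Delta_k$.
\end{thm}

\begin{proof}
Over $B_I$, the map $F$ agrees with $t^I$, which is a continuous function of the valuations of the coordinates of $Z_I$. So $F$ is tropically continuous.

A bound on $t^I$ bounds $|x_j|^{\pm1}$ for $j\notin I$. It also bounds $|x_k|$ and $|\bar x_k|$ from above for $k\in I$, since at most one of $a_k,a_k'$ is positive. So $F$ is proper. On the skeleton of $T_\emptyset$ all $\delta_k$ vanish and $F=\nu$. So $F$ is surjective.

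Let $U\subset B_{I'}$ be $I$-admissible, and suppose that either $F(z)$ or $\nu^I(z)$ lies in $U$. Then $z\in Z_{I'}$. The first case of \eqref{eq_cases} applies for $k\in I'\setminus I$, and the second applies for $k\in I$. In particular $x_k\ne0$ and $\bar x_k\neq0$ respectively. Hence $z\in T_I^\an$ and $t^{I'}(z)=\nu^I(z)$. Lemma \ref{lem_fold} now gives \eqref{eq_local}.

Every point outside $\bigcup\hat\Delta_k$ has an $I$-admissible neighborhood for some $I$, so it is smooth. Consider a point of $\hat\Delta_k$ at which $\sigma_l\ne\kappa$ for all $l\ne k$. A punctured neighborhood of it is covered by the charts of $T_I$ and $T_{I\cup k}$ for one $I$. Their tropical coordinates agree where $|y_k|<1$. Where $|y_k|>1$, they differ by the transvection $\ell\mapsto\ell-\langle m_k,\ell\rangle e_k$. So the affine structure has nontrivial monodromy there, and the point is singular. Such points are dense in $\hat\Delta_k$, and the singular locus is closed.

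On $C_k^\an$ we have $\tau_k=\kappa$ and $y_k=-1$, so $F(C_k^\an)\subset\hat\Delta_k$. Conversely, let $b\in\hat\Delta_k\cap B_I$, so that $k\in I$. Pass to an algebraically closed extension field with value group $\R$. Choose $(x_j)_{j\notin I}$ with $\nu_j=b_j$ and $y_k=-1$, which is possible because $\hat p_k(b)=0$ and $m_k\ne0$. Set $x_k=\bar x_k=0$. For each other $l\in I$, the function $\tau_l$ takes every real value on the conic $x_l\bar x_l=1+y_l$. So we obtain a point of $C_k^\an$ over $b$.
\end{proof}

Taking $\nu=(\log|x_j|)_j$ and $\kappa=0$ proves Theorem \ref{thm_question}.

\section{Proof of the main theorems}\label{s_proof}

\subsection{Analytic embedding $g$}
Let $\s$ have really full rank. The initial torus of $Y$ is $\Spec\Lambda[N]$. Its characters are $w^\gamma=\prod_j\check x_j^{\langle m_j,\gamma\rangle}$, where the $\check x_j$ are the cluster variables of $\s^\vee$, and $\check y_k=w^{e_k}$. The characters of the torus $T_I^\vee\subset Y$ are
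\begin{equation}\label{eq_wI}
w_I^\gamma=w^\gamma\prod_{k\in I}(1+w^{-e_k})^{-\langle m_k,\gamma\rangle}.
\end{equation}

Put $\nu=A^{-1}\val(w)$. Since $\val(w)=\sum_j\val(\check x_j)m_j$, formula \eqref{eq_A} shows that $\nu$ has the shape required in \S\ref{s_B}, with $d_k=1/c_k$ and $\hat p_k=-c_kp_k$. The relation $\sim$ is the same for $\s$ and $\s^\vee$.

Apply Theorem \ref{thm_B} to $\s^\vee$ with this $\nu$ and with $\kappa=\bar\tau(0,0)$. Define
\[
f=\mathsf a^{-1}\circ F:Y^\an\to B .
\]
By \eqref{eq_a}, the homeomorphism $\mathsf a$ sends $\Delta_k$ onto $\hat\Delta_k$, and it matches the two notions of $I$-admissible set. So the singular locus of $f$ is $\Delta$, and $f(C_k^\vee)=\Delta_k$.

\begin{thm}\label{thm_match}
There is an isomorphism $g:X_0^\vee\to f^{-1}(B_0)$ with $f\circ g=\pi_0^\vee$.
\end{thm}

\begin{proof}
We have $\val(1+\check y_k^{-1})=\delta_k-\max\{0,\val(\check y_k)\}$ and $A\nu^I=\val(w)-\sum_{k\in I}\delta_km_k$. So \eqref{eq_wI} gives
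\[
\val(w_I)=A\nu^I+\sum_{k\in I}\max\{0,\langle A\nu^I,e_k\rangle\}\,m_k .
\]
Compare this with \eqref{eq_q} and \eqref{eq_local}. For $I$-admissible $U$, it says that $f^{-1}(U)$ is the domain $\trop^{-1}(q^I(U))$ in $T_I^\vee$, and that $\val(w_I)=q^I\circ f$ on it.

Let $b\in B_0$, and choose a chamber $\mathcal C_I$ whose closure contains $b$. Over a small neighborhood $U$ of $b$, the Floer coordinates $w_I$ identify $X_0^\vee$ with the same domain $\trop^{-1}(q^I(U))$. This defines $g$ over $U$.

Any two chambers adjacent to $b$ are joined near $b$ by crossings of single walls. By Proposition \ref{prop_wall}, the Floer coordinates change across these walls exactly as the characters \eqref{eq_wI} do. So $g$ does not depend on $I$, and the local isomorphisms glue.
\end{proof}

\subsection{A Hartogs theorem}

\begin{prop}\label{prop_Hartogs}
If $V^\vee$ is of finite type, every analytic function on $f^{-1}(B_0)$ extends uniquely to $V^{\vee,\an}$.
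\end{prop}

\begin{proof}
An analytic function on $\trop^{-1}(O)$, with $O\subset\R^n$ open and connected, is given by a single Laurent series. This series converges over the convex hull of $O$.

Let $O$ be the union of the set where all $p_k\neq0$ and a small ball about the origin. It is connected and dense. Over $O$ we have $F=\nu$ and $F^{-1}(O)=\nu^{-1}(O)\subset T_\emptyset^{\vee,\an}$. So the function extends to all of $T_\emptyset^{\vee,\an}$.

The tori $T^\vee_{\{k\}}$ and $T^\vee_\emptyset$ coincide where $|\check y_k|\ne1$. So in the tropical coordinates of $T^\vee_{\{k\}}$, the function is now defined over two complementary open half-spaces. By \eqref{eq_local} near the point $-Le_k$, for large $L$, it is also defined over an open set meeting the hyperplane between them. Hence it extends to $T_{\{k\}}^{\vee,\an}$.

By the identity theorem these extensions agree with one another and with the given function. The complement of $T_\emptyset^\vee\cup\bigcup_kT_{\{k\}}^\vee$ in the normal variety $V^\vee$ has codimension at least two. The Riemann extension theorem \cite{Lu} finishes the proof.
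\end{proof}

\subsection{Proof of Theorems \ref{thm_acyclic} and \ref{thm_general}}
Proposition \ref{prop_fib} provides $\pi$, and Theorem \ref{thm_B} provides $f$. Both have singular locus $\Delta$, which is condition (i). Both induce the affine charts $q^I$, which is condition (ii). Theorem \ref{thm_match} is condition (iii). Items (1)--(3) are contained in Proposition \ref{prop_fib} and Theorem \ref{thm_B}. This proves Theorem \ref{thm_general}(a).

Part (b) follows from Proposition \ref{prop_Stein} and Lemma \ref{lem_ambient}. Part (c) follows from Theorem \ref{thm_match} and Proposition \ref{prop_Hartogs}.

If $\s$ is acyclic, then $X=V$ is smooth and affine, and $Y=V^\vee$. The fibration $\pi\circ\psi^{-1}$ is then a graded Lagrangian fibration on all of $X$ for a Stein K\"ahler form. Its family Floer dual is $f_0$ by part (b). Since Stein K\"ahler forms are unique up to symplectomorphism isotopic to the identity \cite{EG}, Theorem \ref{thm_acyclic} follows. \qed

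\end{document}
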